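\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}\newcommand{\bS}{\mathbb S}
\newcommand{\bN}{\mathbb N}\newcommand{\bF}{\mathbb F}\newcommand{\GG}{\mathbf G}
\newcommand{\cM}{\mathcal M}\newcommand{\cQ}{\mathcal Q}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\fq}{\mathfrak q}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\Top}{\mathrm{Top}}
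\newcommand{\OO}{\mathrm O}\newcommand{\Wh}{\mathrm{Wh}}\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\map}{\mathrm{map}}\newcommand{\Br}{\mathsf{Br}}
\newcommand{\GC}{\mathrm{GC}}\newcommand{\lra}{\longrightarrow}\newcommand{\ul}{\underline}
\DeclareMathOperator{\fib}{fib}
\newcommand{\circled}[1]{\textcircled{\scriptsize #1}}

\title[Torsion for diffeomorphisms of discs]{Torsion in the homotopy groups of diffeomorphisms of even-dimensional discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the homotopy groups of $B\Diff_\partial(D^{2n})$ localised at a prime $p\geq5$, torsion included, in a range of degrees which is about $(p-2)n$ for large $n$ and is quadratic in $n$ for large $p$. They split into homotopy groups of $\Top/\OO(2n-1)$, homotopy groups of one half of the Whitehead spectrum of a point, and graph homology with coefficients in the stable stems.
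\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
For $d\neq4$, Morlet's theorem identifies $B\Diff_\partial(D^d)$ with $\Omega^d_0(\Top(d)/\OO(d))$, so its homotopy groups are the obstruction groups of parametrised smoothing theory. Surgery and pseudoisotopy theory describe them in degrees up to about $d/3$ \cite{Igusa,WW}.

Rationally one can go much further. Kupers and Randal-Williams \cite[Theorem A]{KRW} proved that for $2n\geq6$ and $k\leq4n-10$ the group $\pi_k(B\Diff_\partial(D^{2n}))\otimes\bQ$ is $\bQ$ if $k=2n-1,2n+3,2n+7,\ldots$, and is zero otherwise. These classes are detected by topological Pontrjagin classes, as discovered by Weiss \cite{Weiss}, and Krannich and Kupers \cite{KK} have shown that they exist in all such degrees. The remaining rational classes lie in bands around the multiples of $2n$ \cite{KRW,KRWLie}. Watanabe \cite{Watanabe} constructed classes in the bands from trivalent graphs, and Randal-Williams \cite{RWICM} proposed a description of the bands by graph homology. For odd dimensions see \cite{KrRW}.

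Much less has been calculated about torsion. The closest result is Krannich's \cite{Krannich}, which compares concordances of $D^{2n}$ with $K(\bZ)$ in degrees up to about $2n$, at primes which are large compared with $n$. In this paper we fix the prime and calculate the $p$-local homotopy groups of $B\Diff_\partial(D^{2n})$, both between the bands and inside them.

\subsection{Statement of results}
Let $p\geq5$ be a prime. Spanier--Whitehead duality acts on Waldhausen's spectrum $A(*)$. After localising at $p$, we write
\[A(*)^+\simeq\bS_{(p)}\vee\Wh^+\]
for its $(+1)$-eigenspectrum. The homotopy groups of $\Wh^+$ are finite; see \cite{Rognes,BM} for those of the Whitehead spectrum.

Consider connected graphs with $v$ vertices, all at least trivalent, and $e=v+w$ edges. Loops and multiple edges are allowed. Such graphs, with an ordering of their edges taken up to sign, span a complex of $\bZ_{(p)}$-modules whose differential contracts the edges which are not loops. Its dual is Kontsevich's graph complex $\GC_w^{2n}$, in which a graph has degree $2nw-e$. Let $\GG_w^{2n}$ be the wedge of $p$-local sphere and Moore spectra with the same homology. Then
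\[\pi_k(\GG_w^{2n})\cong\bigoplus_{i+j=k}H_i(\GC_w^{2n};\pi_j\bS),\]
and $\GG^{2n}_w$ has its cells in the band $[w(2n-3),w(2n-1)-1]$.

\begin{atheorem}\label{thm:A}
Let $3\leq r\leq\min(p-2,\frac{2n}3)$. Then for $2\leq k\leq r(n-3)-\frac{r^2}2$ there is an isomorphism
\[\pi_k(B\Diff_\partial(D^{2n}))_{(p)}\cong\pi_{k+2n}\big(\tfrac{\Top}{\OO(2n-1)}\big)_{(p)}\oplus\pi_{k+1}(\Wh^+)\oplus\bigoplus_{w\geq2}\pi_k(\GG_w^{2n}).\]
\end{atheorem}

The first summand contains the exotic spheres and the Pontrjagin classes. Apart from a shift of degrees, the groups in the other two summands do not depend on $n$. We deduce Theorem \ref{thm:A} from a product decomposition of the space whose rational homotopy groups are confined to bands in \cite[Theorem C]{KRW}.

\begin{atheorem}\label{thm:B}
Let $n\geq4$ and $3\leq r\leq\min(p-2,n)$. There is a map
\[\Omega_0^{2n+1}\big(\tfrac{\Top}{\Top(2n)}\big)\lra\Omega^{\infty+1}A(*)^+\times\prod_{2\leq w<r/2}\Omega^\infty\GG_w^{2n}\]
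which is an isomorphism on $p$-local homotopy groups in degrees $<r(n-3)$.
\end{atheorem}

Below the first band no graphs appear, and we obtain the following refinement of \cite[Theorem A]{KRW}.

\begin{acorollary}\label{cor:C}
Let $2n\geq12$ and $p\geq11$. Then for $2\leq k\leq4n-7$ we have
\[\pi_k(B\Diff_\partial(D^{2n}))_{(p)}\cong\pi_{k+2n}\big(\tfrac{\Top}{\OO(2n-1)}\big)_{(p)}\oplus\pi_{k+1}(\Wh^+).\]
\end{acorollary}

\begin{example}\label{ex:low}
A graph with two parallel edges, or two loops at one vertex, is zero in the graph complex, and so is the dumbbell. Hence $\GC_1^{2n}=0$. For $w=2$ three graphs remain: the tetrahedron, the tripod with a loop at each tip, and the graph obtained from the latter by contracting an edge. The last two cancel, as the differential between them is $\pm3$. Thus $\GG_2^{2n}=\bS^{4n-6}_{(p)}$. So in the range of Theorem \ref{thm:A} the tetrahedron generates a direct summand $\pi_{k-4n+6}(\bS)_{(p)}$.
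\end{example}

\begin{remark}
One would like the formula of Theorem \ref{thm:A} for all $2n\geq6$ and in degrees up to about $(p-2)(2n-3)$, where graphs with an automorphism of order $p$ first occur. We fall short of this in two ways. For large $n$ our range is about half as long, because we also use graphs with legs. The bounds on $r$ in terms of $n$ restrict us, roughly, to bands which do not overlap.
\end{remark}

\subsection{Outline of the proof}

\subsubsection{Step \circled{1}: recovering the disc}
As in \cite{KRW} we stabilise the framed disc by copies of $S^n\times S^n$. We compare the resulting manifolds with quadratic forms over the $p$-local sphere spectrum. This gives a variant $Z$ of the framed Torelli space called $X_1$ in \cite{KRW}. By multiple disjunction, the version of $Z$ for the disc is approximated by a finite limit of versions of infinite genus.

\subsubsection{Step \circled{2}: recognising $Z$}
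We show that the homotopy groups of $Z$ are polynomial representations, and that these are detected by twisted homology. We then calculate the twisted homology. Working over the sphere spectrum makes the answer free of torsion. This step replaces the use of algebraicity and Borel's theorem in \cite{KRWTorelli,KRWAlg,KRW}.

\subsubsection{Step \circled{3}: a model for $Z$}
The red-and-black graph resolution of \cite{KRWLie} lifts to the sphere spectrum in low weights. It defines a functor from forms to spaces, whose value on the zero form is $\prod\Omega^\infty\GG_w^{2n}$. We map $Z$ to this model by obstruction theory. The map is defined on a larger space than $Z$, and this produces the splitting in Theorem \ref{thm:B}. (Boavida de Brito and Horel \cite{BH} proved an analogous $p$-local degeneration for spaces of knots, using Galois symmetries instead.)

\subsubsection{Step \circled{4}: varying the dimension}
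Raising $n$ by one moves each band off itself, so stabilisation is nilpotent on the graph factors. This splits off the first summand in Theorem \ref{thm:A}.

\section{Framed manifolds and quadratic forms}

In this section we carry out Step \circled{1}. From now on $n\geq4$ and $\Bbbk=\bZ_{(p)}$. Limits, colimits and fibres are homotopical, $\map$ denotes a mapping spectrum, and a spectrum is $c$-connective if it has no homotopy below degree $c$.

\subsection{Forms}
Let $\Lambda$ be the ring spectrum $\bZ\times_\Bbbk\bS_{(p)}$. For a perfect $\Lambda$-module $X$ put
\[\fq(X)=\fq^{\mathrm{gq}}(\Sigma^{-n}X\otimes_\Lambda\bZ)\times_{\map_\Lambda(X^{\otimes2},\Sigma^{2n}\Bbbk)^{hC_2}}\map_\Lambda(X^{\otimes2},\Sigma^{2n}\bS_{(p)})^{hC_2},\]
where $\fq^{\mathrm{gq}}$ is the derived functor of classical $(-1)^n$-quadratic forms over $\bZ$. This is a Poincar\'e structure in the sense of \cite{CDH}.

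A \emph{form} is a finite sum $P$ of copies of $\Sigma^n\Lambda$ with a point of $\Omega^\infty\fq(P)$. Concretely, it is a quadratic form on $H=\pi_nP$ with a lift of its bilinear form to a map $\lambda\colon(P\otimes P)_{hC_2}\to\Sigma^{2n}\bS_{(p)}$. A map to $P$ is \emph{isotropic} when it comes with a nullhomotopy of the pulled back form. Let $\cQ$ be the $E_\infty$-monoid of unimodular forms. Its fundamental group at $P$ is the isometry group of $H$, and for $k\geq1$ its $(k+1)$st homotopy group is a summand of $H^{\otimes2}\otimes\pi_k\Lambda$.

\begin{lemma}\label{lem:GW}
The group completion $\cQ^{\mathrm{gp}}$ has base component $p$-locally equivalent to $\Omega_0^\infty(A(*)^+\vee\Sigma^{-2n}L(\bZ))$. The map to the first factor is induced by forgetting the form.
\end{lemma}

\begin{proof}
Consider instead free $\bS$-modules with the quadratic structure $\map(X^{\otimes2},\bS^{2n})_{hC_2}$. The resulting monoid maps to $\cQ$, with connected fibres whose homotopy groups are finite of order prime to $p$. So the two group completions agree $p$-locally. By \cite[Theorem B]{HS} the new one is the Grothendieck--Witt space. After inverting $2$ this is the product of the homotopy $C_2$-orbits of $K$-theory and of $L$-theory \cite{CDH}. Quadratic $L$-theory is the same for $\bS$ and $\bZ$.
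\end{proof}

\subsection{Manifolds}\label{sec:manifolds}
Let $N$ be a framed $2n$-manifold and $b$ a nonempty finite set. Collapsing onto the diagonal of the interior gives a map
\[\gamma_b\colon\Sigma^\infty_+N^b\lra\bS^{2n(|b|-1)},\]
natural for framed embeddings. Suppose that $N$ is $(n-1)$-connected with boundary a sphere, and put $K(N)=\Lambda\otimes\fib(\Sigma^\infty_+N\to\bS)$. Then $\lambda=\gamma_{\{1,2\}}$, together with the quadratic refinement determined by the framing, makes $K(N)$ a unimodular form. Disjoint submanifolds do not meet the diagonal, so $K$ takes boundary connected sums to orthogonal sums.

Choose disjoint discs in $\partial D^{2n}$ indexed by $\bN$, called \emph{sites}. At each of them we may attach a copy of $W_{1,1}=S^n\times S^n\setminus\mathrm{int}D^{2n}$, with a framing which is admissible in the sense of \cite{GRW}; its form is then hyperbolic. We make these choices in mirror-image pairs, so that reflection in the first coordinate acts on all that follows.

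For a finite $I\subset\bN$ let $N_I$ be the result of attaching at the sites in $I$, and let $P_I=K(N_I)$. Let $\cM(I)$ be the moduli space of framed manifolds with the same boundary as $N_I$ which become isomorphic to it after further attachments. Let $\cQ(I)\subset\cQ$ consist of the forms stably isomorphic to $P_I$. Then $K\colon\cM(I)\to\cQ(I)$ is natural in $I$. We extend all of this to infinite $I$ by taking colimits.

Write $\cM^+$ and $\cQ^+$ for the plus-constructions of $\cM(\bN)$ and $\cQ(\bN)$, and define
\[A_1(I)=\fib(\cM(I)\to\cM^+),\quad A_2(I)=\fib(\cQ(I)\to\cQ^+),\quad Z(I)=\fib(A_1(I)\to A_2(I)).\]
For infinite $I$ the spaces $\cM(I)$ and $\cQ(I)$ are connected, and we use the following results.
\begin{enumerate}[(i)]
\item The Pontrjagin--Thom map $\cM(I)\to\Omega_0^\infty\bS^{-2n}$ is acyclic. The same holds for framed $(n-1)$-connected manifolds with further boundary spheres, compatibly with filling these in \cite[Theorems 1.2 and 1.5]{GRW}. By the group-completion theorem $\cQ(I)\to\cQ_0^{\mathrm{gp}}$ is acyclic too.
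\item The image of the framed mapping class group contains the commutator subgroup of the isometry group \cite{KRWFr}; see \cite[Section 4.4]{KRW}.
\item In finite genus the framed Torelli space is nilpotent \cite[Theorem 8.4]{KRWAlg}.
\end{enumerate}
By (i) the spaces $A_1(I)$ and $A_2(I)$ are acyclic. Their fundamental groups are perfect central extensions of the commutator subgroups of $\pi_1\cM(I)$ and $\pi_1\cQ(I)$. So by (ii) the map $\pi_1A_1(I)\to\pi_1A_2(I)$ is onto, and $Z(I)$ is connected. Fibres of maps out of nilpotent spaces are nilpotent, so by (iii) it is a filtered colimit of nilpotent spaces.

\subsection{Recovering the disc}
Fix disjoint infinite sets $I_1,\ldots,I_t$ of sites, and for $S\subset\ul t=\{1,\ldots,t\}$ put $I_S=\bigcup_{i\in S}I_i$.

\begin{proposition}\label{prop:cube}
For $t\geq3$ the cube $S\mapsto Z(I_S)$ is $(t(n-2)-2n+3)$-cartesian.
\end{proposition}

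\begin{proof}
It suffices to treat the cubes $\cM(I_S)$ and $\cQ(I_S)$. Their terminal vertices are connected, so we take fibres over the basepoint, which we may do for finite $I_i$ before passing to the colimit. Let $U=\ul t\setminus S$.

For $\cM$ the fibre is the space of framed embeddings into $N_{I_{\ul t}}$ of the copies of $W_{1,1}$ indexed by $I_U$, each fixed on a boundary disc. These have relative handle dimension $n\leq2n-3$. By multiple disjunction \cite{GK}, the cube of spaces of embeddings of unions of $t$ such submanifolds is $(3-2n+t(n-2))$-cartesian. The framing data form a cube of products, which is cartesian.

For $\cQ$ the fibre is a fibre of $\Map(P_{I_U},P_{I_{\ul t}})\to\Omega^\infty\fq(P_{I_U})$. Both terms have degree at most $2$ in $P_{I_U}$, so this cube is cartesian.
\end{proof}

\section{Polynomial representations}

This section and the next carry out Step \circled{2}. Fix an infinite set $I$ of sites and omit it from the notation. Write $H=\pi_nP_I$, $G=\pi_1A_1$ and $\pi=\pi_1A_2$.

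Choose disjoint infinite subsets $J_1,J_2,\ldots\subset I$. Elements of the various $\pi_1A_1(J_i)$ are represented by diffeomorphisms with disjoint supports. Their images in $G$ commute, as perfect subgroups which commute modulo the centre do. Call a $G$-module $V$ \emph{polynomial} if there is a $t$ such that
\begin{equation}\label{eq:poly}(1-g_1)\cdots(1-g_t)V=0\end{equation}
whenever $g_1,\ldots,g_t$ come from distinct $J_i$. Trivial modules and $H$ are polynomial. The class is closed under subquotients and extensions. It is also closed under tensor products, $\mathrm{Tor}$, and functors $F$ of finite Eilenberg--Mac Lane degree $d$. Indeed, for $T$ a set of indices, $\prod_{i\in T}g_i$ acts on $V$ as a sum of terms $\prod_{i\in U}(g_i-1)$ with $|U|<t$. So it acts on $F(V)$ as a sum of terms each involving at most $d(t-1)$ indices.

\begin{proposition}\label{prop:poly}
The $G$-modules $H_1(Z)$ and $\pi_k(Z)$ for $k\geq2$ are polynomial.
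\end{proposition}

\begin{proof}
These modules are built from subquotients of the homotopy groups of $\cM^+$ and $\cQ^+$, the higher homotopy groups of $\cQ$ and $\cM$, and the framed Torelli group. The first two have trivial action, and those of $\cQ$ are polynomial. The homotopy groups of the space of framings are built from trivial modules and their tensor products with $H$. So is the Torelli group, by Kreck \cite{Kreck}. It remains to treat $\pi_k\Diff_\partial(N)$ for $k\geq1$ and $N=N_J$ with $J$ finite, with a bound $t$ independent of $J$.

Let $g_1$ be supported in a copy $W$ of some $W_{h,1}$, and the other $g_i$ away from $W$. The map $\varphi\mapsto\varphi g_1\varphi^{-1}g_1^{-1}$ induces $1-g_1$ on $\pi_k$. It factors as
\[\Diff_\partial(N)\lra\Emb(W,N)\lra\Diff_\partial(N),\]
equivariantly for the other $g_i$, which act on the middle term by postcomposition. So it suffices to prove \eqref{eq:poly} for $\pi_k\Emb(W,N)$.

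By the convergence of embedding calculus \cite{GW}, this group is calculated by a tower of section spaces over complexes of bounded dimension. Their fibres are built from the frame bundle of $N$ and the spaces $\mathrm{Conf}_j(N)$ of ordered configurations. All bounds depend only on $k$ and $n$. So it suffices to prove \eqref{eq:poly} for the homotopy groups of $\mathrm{Conf}_j(N)$. The homology of this simply-connected space is built from tensor powers of $H_*(N)$, by the Fadell--Neuwirth fibrations. The functors $H_i(K(-,m))$ have finite degree, so the claim follows by induction up the Postnikov tower.
\end{proof}

The next proof uses finite differences in the manner of Scorichenko and of Djament and Vespa \cite{DV}.

\begin{proposition}\label{prop:detect}
Let $V\neq0$ be a $\pi$-module which is polynomial as a $G$-module. Then $(V\otimes H^{\otimes u})_\pi\neq0$ for some $u\geq0$.
\end{proposition}

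\begin{proof}
Let $Q$ denote a unimodular subform of $H$ of finite rank. Say that $g\in\pi$ is \emph{supported} in $Q$ if it fixes $Q^\perp$, and call elements with pairwise orthogonal supports \emph{disjoint}. The group $\pi$ is transitive on isometric embeddings $Q\to H$. Indeed, any two are orthogonal to a third, and orthogonal ones are related by a cyclic permutation of three copies of $Q$, which is a commutator. Hence \eqref{eq:poly} holds for all disjoint $g_1,\ldots,g_t$.

Take $t$ minimal. We may replace $V$ by a nonzero quotient, so by induction on $t$ we may assume that $V$ is generated by the images of products of $t-1$ disjoint factors $1-g_i$. Then each $v\in V$ is fixed by all elements which fix some $Q$. For an isometric embedding $\iota\colon Q\to H$ we may therefore put $\iota v=gv$, for any $g\in\pi$ extending $\iota$.

Let $e_1,\ldots,e_u$ be a basis of an isotropic summand of $\iota(Q)^\perp$, and let $\xi_1,\ldots,\xi_u\in Q^\vee$. Define
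\[\beta=\sum_{T\subset\ul u}(-1)^{|T|}\Big(\iota+\sum_{i\in T}\xi_ie_i\Big)v.\]
The $e_i$ can be completed to hyperbolic planes. So by transitivity, whether $\beta$ vanishes does not depend on $\iota$ or the $e_i$.

We claim that it vanishes for $u=t$. We may take $\iota=\iota_0+\sum a_i$, where the $a_i\colon Q\to L_i$ are isomorphisms of groups and the $L_i\oplus\bZ e_i$ are Lagrangians of hyperbolic subforms orthogonal to each other and to $\iota_0(Q)$. The shears $a_i(x)\mapsto a_i(x)+\xi_i(x)e_i$ are induced by disjoint elements $g_i\in\pi$, and $\beta=\prod(1-g_i)\iota v=0$.

Now let $u\geq0$ be maximal such that $\beta$ is not always zero, and fix $e_1,\ldots,e_u$. By maximality, $\beta$ is unchanged on adding $\xi_0e_0$ to $\iota$, provided that $e_0,\ldots,e_u$ is again a basis of an isotropic summand of $\iota(Q)^\perp$. Let $\iota'$ and $\bar\iota$ be orthogonal embeddings of $Q$ and of its negative, at sites not used so far. A sequence of such additions leads from $\iota$ to $\iota+(\iota'+\bar\iota)=\iota'+(\iota+\bar\iota)$, and from there to $\iota'$. So $\beta$ does not depend on $\iota$.

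It follows that $\beta$ is additive in each $\xi_i$. For $\beta(\xi_1+\xi_1',\ldots)-\beta(\xi_1,\ldots)$ is $\beta(\xi_1',\ldots)$ calculated with $\iota+\xi_1e_1$ in place of $\iota$. Putting $\xi_i=\lambda(x_i,-)$ and taking $Q$ large, we get a nonzero homomorphism $V\otimes H^{\otimes u}\to V$. Acting by $g\in\pi$ on $v$ and the $x_i$ has the effect of replacing $\iota$ by $\iota g$. So this homomorphism factors through the coinvariants.
\end{proof}

\section{Twisted homology}

From now on spectra are localised at $p$. We write $K$ or $K_I$ for the tautological local system of spectra on $\cQ(I)$, with fibre $P_I$, and for its pullbacks. We keep $I$ infinite, and let $R$ be a finite set.

\subsection{Manifolds}
For a partition $\varpi$ of $R$ let $\gamma_\varpi$ be the product of the $\gamma_b$ over its parts $b$. The following is a version for spectra of a calculation in \cite[Section 4.6]{KRW}.

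\begin{proposition}\label{prop:geo}
The maps $\gamma_\varpi$, for $\varpi$ without parts of size $1$, give an equivalence $(K^{\otimes R})_{hA_1}\simeq\bigvee_\varpi\bS^{2n(|R|-|\varpi|)}$.
\end{proposition}

\begin{proof}
Filter $N^R$ by the open subsets of tuples with at least $j$ distinct entries. The quotients of $\Sigma^\infty_+N^R$ are $\bigvee_{|\varpi|=j}\Sigma^{2n(|R|-j)}\Sigma^\infty_+\mathrm{Conf}_\varpi(N)$. The maps $\gamma_\varpi$, for all partitions, are triangular with respect to this filtration, and their diagonal entries are induced by $\mathrm{Conf}_\varpi(N)\to*$.

Marking $j$ points in a framed manifold is equivalent to removing $j$ framed discs. So $\mathrm{Conf}_j(N)_{hA_1}$ is acyclic by (i) of Section \ref{sec:manifolds}. Thus the $\gamma_\varpi$ identify $(\Sigma^\infty_+N^R)_{hA_1}$ with the wedge over all partitions. Passing to the fibre of the augmentation $\gamma_{\{i\}}$ in the $i$th factor removes the partitions which have $\{i\}$ as a part.
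\end{proof}

In finite genus $K$ is self-dual, so $\gamma_b$ gives a cohomology class $\kappa_b$ with coefficients in $H^{\otimes b}$. This is the twisted Miller--Morita--Mumford class. For $i\in b$ and $j\in b'$ these classes satisfy the contraction formula
\begin{equation}\label{eq:contract}\lambda_{ij}(\kappa_b\cdot\kappa_{b'})=\kappa_{(b\sqcup b')\setminus\{i,j\}}\end{equation}
in rational cohomology \cite[Section 4.6.3]{KRW}. For $|b|\geq3$ they are compatible with the inclusions $H^{\otimes b}\to(H\oplus H')^{\otimes b}$ given by attaching handles.

\subsection{Forms}
For discrete rings, twisted homology of the following kind is expressed as functor homology by Djament \cite{Djament}. Over the sphere spectrum the answer is simpler.

\begin{proposition}\label{prop:alg}
The groups $H_*(A_2;H^{\otimes R}\otimes\Bbbk)$ vanish in positive degrees. In degree zero, contraction identifies them with the module of $\Bbbk$-valued functions on perfect matchings of $R$.
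\end{proposition}

\begin{proof}
Let $X$ be a finite sum of copies of $\Sigma^{n-m}\Lambda$, with $m\geq1$. We first show that pulling back the form gives a $\Bbbk$-homology equivalence
\begin{equation}\label{eq:pull}\Map_\Lambda(X,P_I)_{hA_2}\lra\Omega^\infty\fq(X).\end{equation}

Let $m=1$. The target is simply-connected. Let $\cJ$ be the $E_\infty$-monoid of unimodular forms with an isotropic map from $X$; it has the same components as $\cQ$. By the group-completion theorem, the fibre of \eqref{eq:pull} is acyclic if $\cQ^{\mathrm{gp}}\to\cJ^{\mathrm{gp}}$ is an equivalence. So we must show that the connected space $\cK=\cJ/\!/\cQ$ is contractible.

Algebraic surgery \cite[II, Section 2.4]{CDH} identifies isotropic maps into a form with cobordisms starting at it. Reversing the cobordism identifies $\cJ$, as a $\cQ$-module, with the space of unimodular forms $P$ with an isotropic split injection $j\colon X'\to P$, where $X'$ is the dual of $\Sigma X$. Unimodular subforms split off, so $\cK$ is the classifying space of the category of pairs $x=(P,j)$ and isometric maps under $X'$. This category has a product $(P,j)\boxplus(P',j')=(P\oplus P',(j,j'))$.

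Let $x_0$ be the hyperbolic form on $X'$ with its standard inclusion. There is a natural map $(j\circ\mathrm{pr},\mathrm{id})\colon x_0\to x\boxplus x_0$. So $\boxplus$ is nullhomotopic on both axes of $\cK\times\cK$, and hence is zero on homotopy groups. On the other hand, if $\bar x$ is $x$ with its form negated, then the diagonal is a natural map $x\to x\boxplus(x\boxplus\bar x)$. So the identity of $\cK$ factors through $\boxplus$, and $\cK$ is contractible.

After localisation $\fq(X)$ is $\map_\Lambda(X^{\otimes2},\bS^{2n})_{hC_2}$. So both sides of \eqref{eq:pull} take the cobar construction $X^\bullet$, whose totalisation is $\Sigma^{-1}X$, to a simplicial space which realises to their value on $\Sigma^{-1}X$. The claim follows for all $m$ by induction.

Now let $X$ have summands indexed by $R$, with $m$ large. Consider the summand of the homology of \eqref{eq:pull} which is killed by omitting any one index, in degrees $<m(|R|+1)$. On the left it is $H_{*-m|R|}(A_2;H^{\otimes R}\otimes\Bbbk)$. The right-hand space is a product of a $(2m-1)$-connected space for each index and a copy of $\Omega^\infty\bS^{2m}$ for each pair of indices. So there it is free on the perfect matchings, in degree $m|R|$. Contraction is surjective, so comparing ranks shows that it is an isomorphism.
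\end{proof}

\section{A graph model}

In this section and the next we carry out Step \circled{3}. Fix $3\leq r\leq p-2$.

\subsection{Construction}
Let $\Br$ be the symmetric monoidal spectral category freely generated by an object $y$ and a map $\lambda\colon(y\otimes y)_{hC_2}\to\bS^{2n}$. Its objects are finite sets. The spectrum $\Br(R,R')$ is a wedge of copies of $\bS^{n(|R'|-|R|)}$, one for each injection $R'\to R$ with a perfect matching of its complement. So $\Bbbk\otimes\Br$ is the downward Brauer category, with each matched pair in degree $-2n$. We give spectral functors on $\Br$ the Day convolution product. A form $P$, possibly of infinite rank, gives a commutative algebra $\ul P\colon R\mapsto P^{\otimes R}$, functorially in isometric maps.

Following \cite[Section 4.6]{KRW}, let $\cP(R)$ be the free $\Bbbk$-module on the partitions of $R$ into parts of size $\geq3$. A part $b$ has degree $2n$ and \emph{weight} $|b|-2$. The operator $\lambda_{ij}$ gives zero if $i$ and $j$ lie in the same part; otherwise it deletes them and merges their parts. Disjoint union makes $\cP$ a commutative algebra, graded by weight.

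A \emph{graph} $\Gamma$ will now mean such a partition together with a partial matching. The parts are its vertices, the matched pairs its edges, and the other elements its legs. If it has $e$ edges, $\ell$ legs and weight $j$, we give it degree $d_\Gamma=n(\ell-j)+e$. We have $e\leq3j/2$, and $\ell\leq j+2$ if it is connected. An automorphism of order $p$ must move $p$ vertices, or $p$ half-edges at one vertex. So for $j<r$ the order of $\mathrm{Aut}(\Gamma)$ is prime to $p$.

Let $\cG$ be the free graded-commutative algebra on the functors
\[\big(\Bbbk\otimes\Br(\mathrm{legs}(\Gamma),-)\otimes\det(\mathrm{edges}(\Gamma))\big)_{\mathrm{Aut}(\Gamma)}[d_\Gamma],\]
for connected $\Gamma$ of weight $<r$. It is spanned by graphs with black edges, which are those of the generators, and red edges, which come from $\Br$. Its differential is the signed sum, over the black edges, of contracting the edge minus colouring it red. Contracting a loop gives zero. Sending black edges to zero and contracting the red ones defines a map $\cG\to\cP$. The following is the resolution used in \cite{KRWLie}.

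\begin{lemma}\label{lem:res}
The map $\cG\to\cP$ is a quasi-isomorphism in weights $<r$.
\end{lemma}

\begin{proof}
Filter by the number of vertices. The associated graded is a sum, over uncoloured graphs, of the coinvariants of a tensor product of acyclic complexes, one for each edge. The groups involved have order prime to $p$, so only graphs without edges contribute.
\end{proof}

\begin{lemma}
There is a weight-graded commutative algebra $\cR$ in spectral functors on $\Br$, with one cell for each generator of $\cG$, and a map $\Bbbk\otimes\cR\to\cG$ matching these which is an equivalence in weights $<r$.
\end{lemma}

\begin{proof}
A cell is the summand of $\Sigma^{d_\Gamma}\Br(\mathrm{legs}(\Gamma),-)$ cut out by the sign character of $\mathrm{Aut}(\Gamma)$ on the edges. Attach the cells in order of their number $e$ of edges. In weights $<p$, free $E_\infty$-algebras and free commutative algebras over $\Bbbk$ agree. The algebra constructed so far is $n(\ell-j)$-connective in weight $j$ and arity $\ell$. The boundary of the next generator lies $e-1<2p-3$ degrees above this, where the $p$-local Hurewicz map is bijective. So it lifts uniquely to an attaching map.
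\end{proof}

We define
\[Y(P)=\Map_{\mathrm{CAlg}}(\cR,\ul P).\]
This is obtained from a point by finitely often taking the fibre of a natural map to some $\Omega^\infty\Sigma E_\Gamma(P)$. Here $E_\Gamma(P)$ is a summand of $\Sigma^{-d_\Gamma}P^{\otimes\ell}$. It is $(nj-e)$-connective, and $nj-e\geq j(n-\frac32)$. In particular $Y(P)$ is $2$-connected and the homotopy groups of $Y(P_I)$ are polynomial. As $\ell\leq r+1$, the cube $S\mapsto Y(P_{I_S})$ is cartesian for $t=r+2$.

For $P$ of finite rank, the coend $F\langle P\rangle=\int^RF(R)\otimes(P^\vee)^{\otimes R}$ is symmetric monoidal in $F$, and $Y(P)=\Map_{\mathrm{CAlg}}(\cR\langle P\rangle,\bS)$.

\begin{lemma}\label{lem:zero}
There is an equivalence $Y(0)\simeq\prod_{2\leq w<r/2}\Omega^\infty\GG_w^{2n}$.
\end{lemma}

\begin{proof}
Setting $P=0$ kills the generators with legs. So $\cG\langle0\rangle$ is free on the duals of the complexes $\GC_w^{2n}$, placed in weight $2w<r$. The weight $2w$ part of $\cR\langle0\rangle$ has its cells in $[-2nw,-2nw+3w]$, and $3w<2p-3$. So the inclusion of generators lifts to a map of spectra $(\GG_w^{2n})^\vee\to\cR\langle0\rangle$.

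The induced map from the free algebra on these spectra is an equivalence in weights $<r$. Both algebras have all their cells in positive weights $<r$, so it is an equivalence on derived indecomposables, and hence an equivalence. Finally, $\GG_1^{2n}=0$ by Example \ref{ex:low}.
\end{proof}

\subsection{The homology of the model}
The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ has layers $X^{\otimes j}_{h\Sigma_j}$ \cite{AK}. So if $X$ is $c$-connective with $c\geq1$, then the diagonals give a map
\begin{equation}\label{eq:tower}\Sigma^\infty_+\Omega^\infty X\lra\prod_{j<p}(X^{\otimes j})^{h\Sigma_j}\end{equation}
whose fibre is $pc$-connective. Put $\theta=\lceil r(n-\frac32)\rceil$, and write $\cP_{<r}$ for the summand of weights $<r$.

\begin{proposition}\label{prop:homology}
The evaluation map $C_*(Y(P);\Bbbk)\to\mathrm{RHom}_{\Br}(\cP_{<r},\Bbbk\otimes\ul P)$ has $\theta$-connective fibre.
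\end{proposition}

\begin{proof}
The target is $\Bbbk\otimes\map(\cR_{<r},\ul P)$, by Lemma \ref{lem:res}. Both sides commute with filtered colimits, so take $P$ of finite rank. Everything is then of finite type, and we may use the map of $E_\infty$-algebras $\bF_p\otimes\cR\langle P\rangle\to C^*(Y(P);\bF_p)$.

Call a map from a weight-graded complex to a complex \emph{good} if its source has cohomology in degrees $\geq j(n-\frac32)$ in each weight $j<r$, and its restriction to weights $<r$ has cone with cohomology in degrees $\geq\theta$. Good maps are closed under tensor products, extensions and filtered colimits. We show that the map above is good by induction over the cells.

Attaching a cell forms a pushout over the free algebra on the dual of $\Sigma E_\Gamma(P)$. By the Eilenberg--Moore theorem, on cochains it forms the pushout over $C^*(\Omega^\infty\Sigma E_\Gamma(P))$. Filter both pushouts by bar degree. The quotients are the previous map, tensored with copies of the suspension of the map of augmentation ideals. By \eqref{eq:tower} the latter is good, as $E_\Gamma(P)$ is $j(n-\frac32)$-connective and $r<p$.
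\end{proof}

\section{Comparison with the model}

We now also assume that $r\leq n$, and take $t=r+2$.

\subsection{Constructing the map}
We seek sections of $Y(K_{I_S})$ over $A_1(I_S)$, compatible as $S$ runs through the nonempty subsets of $\ul t$. Such a family is a map of commutative algebras from $\cR$ to the end
\[\cE(R)=\lim_{\varnothing\neq S\subset S'}\Gamma\big(A_1(I_S);K_{I_{S'}}^{\otimes R}\big).\]
Pairing with $\lambda$ gives a map
\begin{equation}\label{eq:top}\cE(R)\lra\map\big((K^{\otimes R})_{hA_1},\bS^{2n|R|}\big)\simeq\bigvee_\varpi\bS^{2n|\varpi|},\end{equation}
where $\varpi$ is as in Proposition \ref{prop:geo}.

\begin{lemma}\label{lem:E}
Let $\ell=|R|\leq n+1$. Then $\cE(R)$ is $\ell$-connective. If $\ell\geq3$, the component $\cE(R)\to\bS^{2n}$ of \eqref{eq:top} at the partition with one part has $(2n+\ell-3)$-connective fibre.
\end{lemma}

\begin{proof}
Let $I_{S,g}$ consist of the first $g$ sites of each $I_i$ with $i\in S$. Over $A_1(I_{S,g})$ the system $K_{I_{S'}}$ has the constant subsystem $C=P_{I_{S'}\setminus I_{S,g}}$, naturally in $(S,S',g)$. The quotient is $K_{I_{S,g}}$, which is self-dual. This gives a finite filtration of $\cE(R)$ whose quotients are sums, over subsets $R_0\subset R$, of
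\[\lim_{S\subset S',\,g}\map\Big(\big(K_{I_{S,g}}^{\otimes R\setminus R_0}\big)_{hA_1(I_{S,g})},\Sigma^{2n|R\setminus R_0|}C^{\otimes R_0}\Big)\simeq\bigvee_\varpi\Sigma^{2n|\varpi|}\lim_{S\subset S',\,g}C^{\otimes R_0}.\]
Here $\varpi$ runs over the partitions of $R\setminus R_0$ without parts of size $1$. For the equivalence we let the two occurrences of $g$ vary independently, and use Proposition \ref{prop:geo}. The term $R_0=\varnothing$ is the target of \eqref{eq:top}.

Now $C$ is a sum of terms $C_i$ for $i\in\ul t$, each depending only on $g$ and on whether $i$ lies in $S$ and in $S'$. So each resulting summand of $C^{\otimes R_0}$ depends only on $g$ and the intersections of $S$ and $S'$ with some $U\subset\ul t$, where $|U|\leq|R_0|$. If $U\neq\ul t$ then $S\mapsto S\cap U$ has a fully faithful right adjoint, so the end may be formed over the subsets of $U$. In any case it lowers connectivity by at most $|U|$. The limit over $g$ lowers it by at most $1$.

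So for $R_0\neq\varnothing$ the term indexed by $\varpi$ is $(2n|\varpi|+(n-1)|R_0|-1)$-connective. All terms other than $\bS^{2n}$ are therefore $\min(3n-2,\ell(n-1)-1)$-connective when $\ell\geq1$, and $\cE(\varnothing)=\bS$. Both claims follow from $n\geq4$ and $\ell\leq n+1$.
\end{proof}

\begin{proposition}\label{prop:section}
There is a map of commutative algebras $\cR\to\cE$ which sends the graph with one vertex $b$ and no edges to a lift of $\gamma_b$ along \eqref{eq:top}.
\end{proposition}

\begin{proof}
Such lifts exist by Lemma \ref{lem:E}, and can be made symmetric by averaging. Let $\Gamma$ be a connected graph with $e\geq1$ edges, first Betti number $h$, and a set $R$ of $\ell$ legs. Then $\ell\leq n+1$, $e\leq3h+\ell-3$ and $d_\Gamma=2n(1-h)+e$. The obstruction to extending over its cell lies in $\pi_{d_\Gamma-1}\cE(R)$.

If $h\geq1$ then $d_\Gamma-1\leq\ell-1$, so this group vanishes. If $h=0$ then $d_\Gamma-1\leq2n+\ell-4$, so the group injects into $\pi_{e-1}\bS$. This vanishes for $e\geq2$, as $e-1<2p-3$. For $e=1$ it is $\Bbbk$, and the obstruction is detected by evaluation on rational homology. It is the difference of the two sides of \eqref{eq:contract}, so is zero.
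\end{proof}

Taking fibres over the basepoint of $\cQ(I_S)$, these sections give maps
\begin{equation}\label{eq:f}f_S\colon Z(I_S)\lra\fib\big(A_1(I_S)\to\cQ(I_S)\big)\lra Y(P_{I_S}),\end{equation}
natural in $S\neq\varnothing$.

\subsection{Its connectivity}

\begin{proposition}\label{prop:conn}
The map $f_S$ is an isomorphism on $p$-local homotopy groups in degrees $\leq\theta-2$.
\end{proposition}

\begin{proof}
Omit $I_S$ from the notation. The map $f\colon Z\to Y$ is a map of local systems of spaces over $A_2$. Compose it with the map of Proposition \ref{prop:homology}, tensor with $H^{\otimes R}$, and take homology over $A_2$. By Proposition \ref{prop:geo}, the source is dual to the module on the partitions of $R$ into parts of size $\geq2$, with weight $j$ in degree $nj$.

To calculate the target we use Proposition \ref{prop:alg}. A perfect matching of $R'\sqcup R$ is a partial matching $\alpha$ of $R$ together with a Brauer diagram from $R'$ to the set $R\setminus\alpha$ of unmatched elements. So, up to shifts, $R'\mapsto C_*(A_2;H^{\otimes R'\sqcup R}\otimes\Bbbk)$ is the sum over $\alpha$ of the duals of the functors $\Bbbk\otimes\Br(-,R\setminus\alpha)$. As $\cP_{<r}$ is perfect, the Yoneda lemma identifies the target with $\bigoplus_\alpha\cP_{<r}(R\setminus\alpha)^\vee$.

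The map between them evaluates products of the $\gamma_b$ and $\lambda$. So it is the projection onto weights $<r$, and its fibre is $nr$-connective. Together with Proposition \ref{prop:homology}, this shows that $C_*(Y,Z;\Bbbk)\otimes H^{\otimes R}$ has no homology over $A_2$ in degrees $<\theta$.

Suppose that the first nonzero group $V=H_i(Y,Z;\Bbbk)$ has $i<\theta$. Then $(V\otimes H^{\otimes R})_\pi=0$ for all $R$. If $i=2$ then $V=H_1(Z;\Bbbk)$. If $i>2$ then $Z_{(p)}$ is simply-connected, as $Z$ is a filtered colimit of nilpotent spaces, and $V=\pi_i(Y,Z_{(p)})$. In both cases $V$ is polynomial by Proposition \ref{prop:poly}. This contradicts Proposition \ref{prop:detect}.
\end{proof}

\section{The proofs of Theorems \ref{thm:A} and \ref{thm:B}, and Corollary \ref{cor:C}}

In this section all homotopy groups are localised at $p$.

\subsection{The proof of Theorem \ref{thm:B}}
Since $\cQ(\varnothing)$ is a point, the second map of \eqref{eq:f} gives
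\[\phi\colon A_1(\varnothing)\lra\lim_{S\neq\varnothing}Y(P_{I_S})\simeq Y(0).\]
Consider its restriction to $Z(\varnothing)$. By Proposition \ref{prop:cube}, the map $Z(\varnothing)\to\lim Z(I_S)$ is an isomorphism on homotopy groups in degrees $\leq r(n-2)-2$. The punctured cube has dimension $r+1$. So by Proposition \ref{prop:conn}, $\lim f_S$ is an isomorphism in positive degrees $\leq\theta-r-3$. Both bounds are at least $r(n-3)-1$. Hence for $k<r(n-3)$ the map $\phi$ splits the long exact sequence of $Z(\varnothing)\to A_1(\varnothing)\to\Omega\cQ^+$. By Lemma \ref{lem:GW}, the map
\begin{equation}\label{eq:split}(\chi,\sigma,\phi)\colon\pi_kA_1(\varnothing)\lra\pi_{k+1}A(*)^+\oplus L_{k+2n+1}(\bZ)\oplus\pi_kY(0)\end{equation}
is therefore injective for $k=1$ and bijective for $2\leq k<r(n-3)$. Moreover $\sigma$ is still onto for $k=r(n-3)$.

The base component of $\cM(\varnothing)$ is that of $B\Diff^\fr_\partial(D^{2n})$, which smoothing theory identifies with $\Omega_0^{2n}\Top(2n)$. The Pontrjagin--Thom map to $\cM^+\simeq\Omega_0^{2n}\mathrm G$, where $\mathrm G=\mathrm{GL}_1(\bS)$, records the framed bordism class of the total space of a disc bundle. It is thus induced by the usual map $\Top(2n)\to\Top\to\mathrm G$; see \cite{BL} for these identifications. So $A_1(\varnothing)\simeq\Omega^{2n+1}(\mathrm G/\Top(2n))$ on base components.

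Under this equivalence $\sigma$ agrees, up to sign, with the map to $\pi_{k+2n+1}(\mathrm G/\Top)\cong L_{k+2n+1}(\bZ)$. Indeed, the target is torsion-free, so we may replace a class by a multiple. The homotopy groups of $\cM^+$ are finite. So after attaching handles, the corresponding disc bundle bounds a framed $W_{g,1}$-bundle over a stably framed manifold. One invariant is an eighth of the signature of the total space. The other is an eighth of the signature of the base with coefficients in $H$. These agree by Meyer's formula; see \cite{RWSig} and \cite[Section 4.8]{KRW}.

Now $\Top/\Top(2n)$ is the fibre of $\mathrm G/\Top(2n)\to\mathrm G/\Top$. So for $1\leq k<r(n-3)$ its homotopy group in degree $k+2n+1$ is the kernel of $\sigma$. By \eqref{eq:split} and Lemma \ref{lem:zero}, $(\chi,\phi)$ is the required map; for $k=1$ its target vanishes.\qed

\subsection{The reflection}\label{sec:refl}
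Write $E_n=\Top/\Top(2n)$, and let $\OO(2n-1)$ act on the last $2n-1$ coordinates of $\mathbb R^{2n}$. There is a fibre sequence
\begin{equation}\label{eq:fib}\tfrac{\Top(2n)}{\OO(2n-1)}\lra\tfrac{\Top}{\OO(2n-1)}\overset{a_n}\lra E_n.\end{equation}
The action of $\Top(2n)$ on pairs of distinct points retracts its fibre onto $\OO(2n)/\OO(2n-1)$. So this fibre is $S^{2n-1}\times\Top(2n)/\OO(2n)$.

Let $c$ denote conjugation by the reflection in the first coordinate. It is homotopic to the identity on $\Top/\OO(2n-1)$, since it fixes the copy of $\Top$ which acts on the other coordinates. As in \cite[Section 6.5]{KRW}, reflecting framed discs acts on $\Omega^{2n+1}E_n$ by $c$ together with the reversal of one loop coordinate. Reflecting a framed manifold $N$ does not change the underlying module of $K(N)$, so it does not change $\chi$. Thus $\chi c\simeq-\chi$, after a further looping. As $p$ is odd, \emph{the map $\chi$ is null on the loops of $a_n$}.

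\begin{proof}[Proof of Corollary \ref{cor:C}]
Take $r=6$ in Theorem \ref{thm:B}. For $k\leq4n-7$ it gives $\pi_{k+2n+1}E_n\cong\pi_{k+1}A(*)^+$, on which $c$ acts by $-1$. So the long exact sequence of \eqref{eq:fib} splits into eigenspaces, and
\begin{equation}\label{eq:sum}\pi_{k+2n}(S^{2n-1})\oplus\pi_k(B\Diff_\partial(D^{2n}))\cong\pi_{k+2n}\big(\tfrac{\Top}{\OO(2n-1)}\big)\oplus\pi_{k+2n+1}(E_n).\end{equation}
The map $S^{2m-1}\to\Omega^\infty\bS^{2m-1}$ is $p$-locally $(2mp-3)$-connected, so the first term is $\pi_{k+1}\bS$. All groups are finitely generated, those of $A(*)$ by \cite{Dwyer}. So we may cancel this term against the same summand of $\pi_{k+1}A(*)^+$.
\end{proof}

\subsection{Varying the dimension}
It remains to carry out Step \circled{4}.

\begin{lemma}\label{lem:linear}
Let $X$ be a $c$-connective spectrum with $c\geq2$, and let $F$ be a spectrum with homotopy groups only in degrees $<pc$. For each based map $f\colon\Omega^\infty X\to\Omega^\infty F$, the map $\Omega f$ is homotopic to an infinite loop map.
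\end{lemma}

\begin{proof}
The adjoint of $f$ factors through \eqref{eq:tower}. So $f$ is the sum of an infinite loop map and of maps which factor through a reduced diagonal $\Omega^\infty X\to(\Omega^\infty X)^{\wedge j}$ with $j\geq2$. These become null after looping.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We will prove \eqref{eq:sum}. The theorem then follows from Theorem \ref{thm:B} by the same cancellation as above, since $\pi_k\GG_w^{2n}=0$ for $2w\geq r$. For $k\leq4n-7$ the eigenspace argument applies, so suppose that $k>4n-7$.

Put $s=\lfloor\frac{r-3}2\rfloor$ and $n'=n-s$. For $n'\leq\nu\leq n$ let $\bar E_\nu$ be the localisation of $E_\nu$, truncated above degree $k+2n+1$. It suffices to show that $a_n\colon\Top/\OO(2n-1)\to\bar E_n$ is null after applying $\Omega_0^{2n+6}$.

The hypotheses give $r\leq n'$, $n'\geq4$ and $k+2s<r(n'-3)$. So Theorem \ref{thm:B} applies to each $\bar E_\nu$. It writes $\Omega_0^{2n+3}\bar E_\nu$ as a product of a $K$-theory factor and a graph factor. The latter is a truncation of $\Omega^{\infty+2n+3}X_\nu$, where
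\[X_\nu=\bigvee_{w=2}^{s+1}\Sigma^{2\nu+1}\GG_w^{2\nu}.\]

We first restrict $a_n$ to $\Top/\OO(2n'-1)$, where it is $a_{n'}$ followed by $s$ stabilisation maps. At each stage the component in the $K$-theory factor is null, by Section \ref{sec:refl}. So the restriction factors through the composite of the $s$ induced maps between graph factors. The spectra $\Sigma^{-2n-3}X_\nu$ are $2n$-connective and $k<pn$. Hence by Lemma \ref{lem:linear} these maps come from maps of truncated spectra after one more looping. The $w$th summand of $X_\nu$ has its cells in dimensions $\leq2\nu+w(2\nu-1)$, while that of $X_{\nu+1}$ is $(2\nu+3+w(2\nu-1))$-connective. So each map strictly lowers $w$. There are only $s$ values of $w$, so the composite is null. Thus $\Omega_0^{2n+4}a_n$ is null on $\Omega_0^{2n+4}(\Top/\OO(2n'-1))$.

It follows that $\Omega_0^{2n+5}a_n$ factors through $\Omega^{2n+4}V$, where $V=\OO(2n-1)/\OO(2n'-1)$. The cohomology of $V_{(p)}$ is exterior on classes of degrees $4i-1$ for $n'\leq i<n$. These degrees differ by less than $2p-2$, so the classes are detected by spheres, and $\Omega V_{(p)}\simeq\prod\Omega S^{4i-1}_{(p)}$. In degrees $\leq k$ we may therefore identify $\Omega^{2n+4}V$ with $\Omega^\infty X$, where $X$ is a wedge of spheres of dimensions between $2n-4s-5$ and $2n-9$.

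We have $2n-4s-5\geq2n-2r+1>n-\frac r2$, so $k<p(2n-4s-5)$ and Lemma \ref{lem:linear} applies again. After looping, the component in the graph factor thus comes from a map of spectra from $X$ to a $(4n-10)$-connective spectrum. This is null for dimension reasons. The component of $\Omega_0^{2n+6}a_n$ in the $K$-theory factor is null as before, which completes the proof.
\end{proof}

\end{document}
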